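\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{On quasi-isometries between random subsets\\ of Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Bernoulli subset of a finitely generated group is a random metric space, with the distance induced by the word metric. A question that goes back to Mikl\'os Ab\'ert asks whether two independent samples are almost surely quasi-isometric. The answer is known to be positive for $\ZZ$ and negative for products of trees. We settle the question for the real Heisenberg groups of all dimensions, where the answer is positive, and for the Heisenberg group over the Gaussian integers, where it is negative. Both answers therefore occur among nilpotent groups of step two.
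\end{abstract}

\textbf{Keywords:} quasi-isometry, Bernoulli percolation, Heisenberg group, multi-scale analysis.

\section{Introduction}

Let $\mathbb K$ be $\RR$ or $\CC$, and put $\omega(v,v')=\sum_{i=1}^n(v_iv'_{n+i}-v_{n+i}v'_i)$ for $v,v'\in\mathbb K^{2n}$. The Heisenberg group $\HH_n(\mathbb K)$ is the set $\mathbb K^{2n}\times\mathbb K$ with the product
\[
(v,t)(v',t')=\big(v+v',\,t+t'+\omega(v,v')\big).
\]
We give it the left invariant Carnot--Carath\'eodory distance $d$, recalled in Section \ref{geo}. The points with coordinates in $\ZZ$, respectively $\ZZ[i]$, form a lattice. On any lattice, $d$ is comparable to the word metric.

\begin{definition}
A map $h\colon X\to Y$ between metric spaces is a $K$-quasi-isometry if every point of $Y$ is within distance $K$ of $h(X)$ and
\[
K^{-1}d(x,x')-K\le d(h(x),h(x'))\le Kd(x,x')+K\qquad\text{for all }x,x'\in X.
\]
The spaces are quasi-isometric if such a map exists for some $K$.
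\end{definition}

A Bernoulli subset of a group, with parameter $p$, contains each element independently with probability $p$. We study the following question.

\medskip
\noindent\emph{Given a finitely generated group, are two independent Bernoulli subsets, with the induced metric, almost surely quasi-isometric?}
\medskip

Ab\'ert asked this in 2003 for infinite percolation clusters. The form above, which disregards connectivity, was proposed for $\ZZ^d$ by Szegedy and by Benjamini; see Peled \cite{Pe} for the history and the first quantitative result. Basu and Sly \cite{BS} proved that the answer is positive for $\ZZ$, and a related embedding problem in higher dimensions was solved in \cite{BSS}. Ab\'ert suggested that the rigidity of spaces of higher rank should produce negative answers. Li, Yu and Zheng \cite{LYZ} recently confirmed this for products of trees.

To our knowledge, the question has not been answered for any nilpotent group that is not virtually abelian, and no amenable group was known to have a negative answer. In the two theorems below, $X$ and $Y$ are independent Bernoulli subsets of a lattice $\Gamma$, with arbitrary parameters $p,p'\in(0,1)$.

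\begin{theorem}\label{complex}
If $\Gamma$ is a lattice in $\HH_1(\CC)$, then almost surely $X$ and $Y$ are not quasi-isometric.
\end{theorem}

\begin{theorem}\label{real}
If $\Gamma$ is a lattice in $\HH_n(\RR)$, $n\ge1$, then almost surely $X$ and $Y$ are quasi-isometric. More precisely, there is a constant $K=K(\Gamma,p,p')$ such that almost surely some $K$-bi-Lipschitz homeomorphism of $\HH_n(\RR)$ takes $X$ to within Hausdorff distance $K$ of $Y$.
\end{theorem}

Both results extend to Poisson processes, since the occupied translates of a fundamental domain form a Bernoulli subset. Lattices in $\HH_1(\CC)$ and in $\HH_3(\RR)$ have step two and growth of degree eight, so these data do not determine the answer. We do not classify all nilpotent groups, and we do not treat the intrinsic metric of percolation clusters.

The two answers are decided by the large holes of the random sets. A very large hole of $X$ has no counterpart of the same size nearby in $Y$, so a quasi-isometry has to shrink it. In the real case this can be done by contact maps of compact support. In the complex case every quasi-isometry is close to a single automorphism, even on the scale of the hole.

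Section \ref{geo} collects the geometric tools. In Section \ref{rig} we turn a theorem of Kleiner, M\"uller and Xie \cite{KMX} into a rigidity estimate with a power saving, and in Section \ref{pc} we deduce Theorem \ref{complex}. Sections \ref{group} and \ref{pr} contain the multi-scale proof of Theorem \ref{real}, whose probability estimates are left to the Appendix.

\section{Horizontal curves and contact maps}\label{geo}

Let $G$ be one of the groups above, with identity $o$. Put $\pi(v,t)=v$ and $\delta_r(v,t)=(rv,r^2t)$. A Lipschitz curve $(v(s),t(s))$ is \emph{horizontal} if $\dot t=\omega(v,\dot v)$, and its speed is $|\dot v|$. The distance $d$ is the least length of a horizontal curve joining two points. It is multiplied by $r$ under $\delta_r$. With $\|x\|=d(o,x)$ we have
\begin{equation}\label{gauge}
d\big((v,t),(v',t')\big)\asymp|v'-v|+|t'-t-\omega(v,v')|^{1/2}.
\end{equation}
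In particular $d(xy,y)=O(\|y\|^{1/2})$ for fixed $x$, as $y\to\infty$. The ball $B(x,r)$ has volume proportional to $r^Q$, where $Q=2n+2$ for $\HH_n(\RR)$ and $Q=8$ for $\HH_1(\CC)$.

A \emph{graded automorphism} is an automorphism that commutes with the dilations. It is determined by the real linear map $A$ that it induces on the first factor. We denote it by $\Phi_A$; its Lipschitz constant is $\|A\|$. A map $x\mapsto y\Phi_A(x)$ is \emph{affine}, with \emph{linear part} $A$.

A \emph{contact map} is a smooth diffeomorphism $\varphi$ of $G$ that preserves horizontal curves. Its horizontal derivative $D\varphi(x)$, which transforms the velocities $\dot v$, is the linear part of a graded automorphism. The chain rule holds, and the Lipschitz constant of $\varphi$ is $\sup\|D\varphi\|$.

\begin{lemma}\label{area}
Let $\gamma,\tilde\gamma\colon[0,R]\to G$ be horizontal curves of speed at most $K$ with the same starting point. If $|\pi\gamma-\pi\tilde\gamma|\le\kappa$ throughout, then
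\[
d(\gamma(R),\tilde\gamma(R))\le C\big(\kappa+\sqrt{KR\kappa}\big).
\]
\end{lemma}

\begin{proof}
We may assume that the curves $(v,t)$ and $(\tilde v,\tilde t)$ start at $o$. Then
\[
t(R)-\tilde t(R)=\int\omega(v-\tilde v,dv)+\int\omega(\tilde v,d(v-\tilde v)).
\]
After integrating the second term by parts, this is at most $3KR\kappa$ in modulus. Also $|\omega(\tilde v,v)|=|\omega(\tilde v,v-\tilde v)|\le KR\kappa$. Now use \eqref{gauge}.
\end{proof}

Suppose that a contact map $\varphi$ agrees at $x$ with an affine map $a$ of linear part $A$, where $\|A\|\le K$. Applying the lemma along geodesics from $x$, we get for $\eps\le1$
\begin{equation}\label{close}
\|D\varphi-A\|\le\eps\text{ on }B(x,R)\quad\Longrightarrow\quad d(\varphi,a)\le C_KR\sqrt\eps\text{ on }B(x,R).
\end{equation}

The next lemma is special to the real case. It shrinks a ball and moves it, by a map that is almost conformal.

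\begin{lemma}\label{surgery}
Let $G=\HH_n(\RR)$ and $\lambda\ge1$. There is $C=C(n,\lambda)$ such that the following holds for all large $g$. Given $\rho>0$, $\mu\in[\lambda^{-2},1]$ and points with $d(x,y)\le g\rho$, there is a contact map $w$ such that:
\begin{itemize}
\item[(i)] $w(z)=y\,\delta_\mu(x^{-1}z)$ on $B(x,10\rho)$, and $w$ is the identity outside $B(x,g^2\rho)$;
\item[(ii)] at each point, $\|\nu^{-1}Dw-\mathrm{Id}\|\le C/\log g$ for some $\nu\in[\mu,1]$;
\item[(iii)] $Dw$ is $(C/\rho)$-Lipschitz.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $x=o$ and $\rho=1$. Recall that evaluating the form $dt-\omega(v,dv)$ gives a bijection from contact vector fields to smooth functions, whose inverse is a linear differential operator (see \cite{KR}). We cut off a contact field by multiplying its function by a fixed smooth function, equal to $1$ on $B(o,2/3)$ and supported in $B(o,9/10)$.

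Let $u_s$ be the flow of the cut-off generator of $(\delta_{e^{-s}})_s$. For $0\le s\le1$ it equals $\delta_{e^{-s}}$ on $B(o,2/3)$, and $Du_s-\mathrm{Id}$ has $C^1$ norm $O(s)$. Put $J=\lfloor\log_2(g/10)\rfloor$, $s=J^{-1}\log(1/\mu)$ and $r_i=2^{-i}g$. Let $w_1$ be the identity outside $B(o,r_0)$, equal to $\delta_\mu$ on $B(o,r_J)$, and
\[
w_1=\delta_{e^{-is}}\circ\delta_{r_i}\circ u_s\circ\delta_{1/r_i}\quad\text{on }B(o,r_i)\setminus B(o,r_{i+1}),\quad 0\le i<J.
\]
These formulas agree near the common boundaries. So $w_1$ is a proper local diffeomorphism, hence a contact map, and it satisfies (ii) and (iii).

The point $y'=\delta_{g^{-2}}y$ has norm at most $1/g$. Cut off the generator of the left translations by the one-parameter group through $y'$. The time-one map is $O(1/g)$-close to the identity in $C^2$, and equals left translation by $y'$ on $B(o,1/4)$. Let $w_2$ be its conjugate by $\delta_{g^2}$, and take $w=w_2\circ w_1$.
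\end{proof}

\section{Rigidity}\label{rig}

In this section and the next, $G=\HH_1(\CC)$. We use the following theorem of Kleiner, M\"uller and Xie \cite{KMX}: \emph{the group of quasiconformal homeomorphisms of $\HH_n(\CC)$ is generated by left translations, complex graded automorphisms and complex conjugation.} In particular, every bi-Lipschitz homeomorphism of $G$ is affine, and its linear part is complex linear or antilinear.

Since a Bernoulli subset has unbounded holes, we need maps with a growing additive error, as in \cite{Co}.

\begin{definition}
A map $f\colon G\to G$ with $f(o)=o$ is a $K$-map if, for all $x,y$,
\[
K^{-1}d(x,y)-E\le d(f(x),f(y))\le Kd(x,y)+E,\qquad E=K(1+\|x\|+\|y\|)^{1/2}.
\]
\end{definition}

\begin{theorem}\label{rigid}
For every $K$ there are $C<\infty$ and $c\in(0,1/2]$ such that every $K$-map $f$ satisfies
\[
d(f(x),\Phi(x))\le C(1+\|x\|)^{1-c},\qquad x\in G,
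\]
for some $K$-bi-Lipschitz graded automorphism $\Phi$.
\end{theorem}

A bounded error cannot be expected, even for quasi-isometries of $G$, because of the central shears in \cite{Xi}. The proof uses two lemmas. Constants in this section depend only on $K$ unless indicated.

\begin{lemma}\label{soft}
For every $\eps>0$ there is $r_0=r_0(K,\eps)$ with the following property. If $f$ is a $K$-map, $r\ge r_0$ and $\|x\|\le r^{3/2}$, then there is a $K$-bi-Lipschitz affine map $a$ with $a(x)=f(x)$ and $d(f,a)\le\eps r$ on $B(x,r)$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $r\to\infty$. On bounded sets, the maps $y\mapsto\delta_{1/r}(f(x)^{-1}f(x\,\delta_ry))$ are $K$-bi-Lipschitz up to an additive error $O(r^{-1/4})$. A subsequence converges locally uniformly to a $K$-bi-Lipschitz map. Its image is closed, and open by invariance of domain. The limit is therefore a homeomorphism of $G$, hence affine, which is a contradiction.
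\end{proof}

\begin{lemma}\label{lines}
Let $f$ be a $K$-map and $e\in\CC^2$ a unit vector. There is a complex line $\Sigma(e)\subset\CC^2$ through $0$ such that, for all $x\in G$ and $z\in\CC$,
\[
\operatorname{dist}\big(\pi f(x(ze,0))-\pi f(x),\,\Sigma(e)\big)\le C(1+\|x\|+|z|)^{1-c}.
\]
\end{lemma}

\begin{proof}
The map $z\mapsto x(ze,0)$ embeds $\CC$ isometrically in $G$. Put $F(z)=\pi f(x(ze,0))$. For a disc $D(z,r)\subset\CC$, let $\beta(z,r)$ be the least number such that $F(D(z,r))$ lies within distance $r\beta(z,r)$ of a complex affine line. We use the improvement of flatness scheme that is customary in regularity theory.

We claim that there is $M=M(K)\ge8$ such that the following holds for all large $R\ge\|x\|$. If $R^{0.9}\le r\le R^{1.1}$ and $|z_0|\le R^{1.2}$, then
\begin{equation}\label{improve}
\beta(z_0,r)\le\tfrac12\beta^*+CR^{-0.3},\qquad
\beta^*:=\max\Big\{\beta(z_0,Mr),\sup_{z\in D(z_0,r)}\beta(z,r/M)\Big\}.
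\end{equation}
In proving this we write $C_M$ for constants that may depend on $M$.

\smallskip
\noindent\emph{Normalization.} Put $\eps=1/(100KM)$ and $D=D(z_0,Mr)$. By Lemma \ref{soft}, on $D$ the map $F$ is within $\eps r$ of a complex affine or anti-affine map. Translate the $z$-plane so that $z_0=0$, reflect it if necessary, and compose $f$ with an isometric affine map of $G$. We then have
\begin{equation}\label{axis}
|F(z)-(\kappa z,0)|\le\eps r\quad\text{on }D,\qquad\text{with }\kappa\in[1/K,K].
\end{equation}

Put $\eta=R^{0.6}$. In the region considered, the additive error of $f$ is $O(\eta)$. Triangulate a square grid of mesh $\eta$, and let $w,u,t$ be the piecewise affine interpolations of the three coordinates of $f(x(ze,0))$. Then $|(w,u)-F|\le C\eta$ and $|\nabla w|+|\nabla u|\le C$. On a triangle with vertex $z_1$, the affine function $t-\omega(F(z_1),(w,u))$ has oscillation $O(\eta^2)$ by \eqref{gauge}, hence gradient $O(\eta)$. So the form $dt-w\,du+u\,dw$ is $O(\eta)$ pointwise. Its exterior derivative is $-2\,dw\wedge du$. For every Lipschitz $\psi$ with compact support in $D$ we therefore have
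\begin{equation}\label{flux}
\Big|\int\psi\,dw\wedge du\Big|\le C\eta\int|\nabla\psi|.
\end{equation}

Let $J$ be the signed Jacobian of $w$, and let $\chi$ be a smooth function supported in $\{|\zeta|\le\kappa Mr/2\}$. For large $R$ we have $|w-\kappa z|\le2\eps r$ on $D$, so $w$ has degree one over that disc. Stokes' theorem gives $\int_D\chi(w)\,dw\wedge du=2i\int_Du\,(\bar\partial\chi)(w)J$. Together with \eqref{flux}, these facts give
\begin{equation}\label{two}
\int_D\chi(w)J=\int_\CC\chi,\qquad
\Big|\int_Du\,(\bar\partial\chi)(w)J\Big|\le C_M\,\eta\,r^2\sup|\nabla\chi|.
\end{equation}

\smallskip
\noindent\emph{An approximate mean value property.} Fix a smooth radial probability density $k$ on the unit disc and put $k_s=s^{-2}k(\cdot/s)$. With $s_1=\kappa r/(4M)$ and $s_2=\kappa Mr/4$, define
\[
U_j(\zeta)=\int_Du\,k_{s_j}(w-\zeta)\,J,\qquad|\zeta|\le2\kappa r,\quad j=1,2.
\]
The function $k_{s_2}-k_{s_1}$ is the $\bar\partial$-derivative of
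\[
\zeta\mapsto\frac1{\pi\zeta}\int_{D(0,|\zeta|)}(k_{s_2}-k_{s_1}),
\]
which is smooth, vanishes for $|\zeta|\ge s_2$, and has gradient at most $C_Mr^{-2}$. Applying the second part of \eqref{two} to translates of this function and of $k_{s_2}$, we get
\begin{equation}\label{mean}
|U_2-U_1|\le C_M\eta,\qquad|\bar\partial U_2|\le C_M\eta/r.
\end{equation}
By the first part of \eqref{two} and radial symmetry, every complex affine function $l$ satisfies
\begin{equation}\label{repro}
U_j(\zeta)=l(\zeta)+\int_D(u-l(w))\,k_{s_j}(w-\zeta)\,J.
\end{equation}

By \eqref{axis}, the optimal lines for the discs that occur in $\beta^*$ are graphs of complex affine functions of slope at most $1$ in modulus. For the disc $D$ this gives $l$ with $|u-l(w)|\le C(\beta^*Mr+\eta)$ on $D$. Differentiating \eqref{repro} twice yields
\[
|\nabla^2U_2|\le C(\beta^*Mr+\eta)(Mr)^{-2}.
\]
By Taylor's formula and \eqref{mean}, $U_2$ is within $C\beta^*r/M+C_M\eta$ of a complex affine function on $\{|\zeta|\le2\kappa r\}$.

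Now let $z\in D(0,r)$. The function $k_{s_1}(w-w(z))$ on $D$ is supported in $D(z,r/M)$. Using \eqref{repro} with the optimal line of that disc gives
\[
|U_1(w(z))-u(z)|\le C(\beta^*r/M+\eta).
\]
Combining these bounds with \eqref{mean}, we obtain $\beta(0,r)\le C\beta^*/M+C_M\eta/r$, where $C$ does not depend on $M$. A large $M$ gives \eqref{improve}.

\smallskip
\noindent\emph{Iteration.} Return to the original coordinates. Starting from $(0,R)$, apply \eqref{improve} $\lfloor\log R/(10\log M)\rfloor$ times. All radii stay in $[R^{0.9},R^{1.1}]$ and all centres in $D(0,R^{1.2})$, and $\beta\le C$ in this range. Hence $\beta(0,R)\le CR^{-c}$.

By Lemma \ref{soft}, $|F(R/2)-F(0)|\ge R/(4K)$ for large $R$. So the optimal lines at radii $R$ and $R'\in[R,2R]$ make an angle $O(R^{-c})$. Their directions converge, at this rate, to a line $\Sigma(e)$. The estimate follows on taking $R$ to be a large constant multiple of $1+\|x\|+|z|$. Finally, $\Sigma(e)$ does not depend on $x$, since changing $x$ changes $F(z)$ by $O(|z|^{1/2})$ as $z\to\infty$.
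\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{soft} and compactness, there are a $K$-bi-Lipschitz graded automorphism $\Phi$ and radii $r_j\to\infty$ such that $d(f,\Phi)=o(r_j)$ on $B(o,r_j)$. Replacing $f$ by the $K^2$-map $\Phi^{-1}f$, we may assume that $\Phi$ is the identity. Then $\Sigma(e)=\CC e$ for every $e$. We may take $c\le1/2$ in Lemma \ref{lines}.

We will apply Lemma \ref{area} to curves $f\circ\gamma$, where $R\ge1$ and $\gamma\colon[0,R]\to B(o,3R)$ has speed at most $1$. To do so, divide $[0,R]$ into $\lceil R^{1/2}\rceil$ equal parts and join the images of the division points by geodesics. This gives a horizontal curve of bounded speed, which has the same ends as $f\circ\gamma$ and stays within $CR^{1/2}$ of it.

We first show that
\begin{equation}\label{fibre}
\pi x=\pi x'\quad\Longrightarrow\quad|\pi f(x)-\pi f(x')|\le C\rho^{1-c/2},\qquad\rho=1+\|x\|+\|x'\|.
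\end{equation}
We may assume that $\rho$ is large. Put $R=\rho^{1+c/2}$ and fix a unit vector $e$. Take the horizontal curve just constructed for $\gamma(s)=x(se,0)$, and let $\zeta(s)e$ be the orthogonal projection on $\CC e$ of its displacement in $\CC^2$. The curve $f(x)(\zeta(s)e,0)$ is also horizontal. By Lemmas \ref{lines} and \ref{area}, with $z=\zeta(R)$,
\[
d\big(f(x(Re,0)),\,f(x)(ze,0)\big)\le CR^{1-c/2}\le C\rho.
\]
In particular $|z|\ge R/C$. The same holds for $x'$, with some $z'$.

Since $x^{-1}x'$ is central, the points $x(Re,0)$ and $x'(Re,0)$ are at distance at most $\rho$. Write $f(x)^{-1}f(x')=(\Delta,T)$, where $|\Delta|\le C\rho$ and $|T|\le C\rho^2$. It follows that
\[
(-ze,0)(\Delta,T)(z'e,0)=\big(\Delta+(z'-z)e,\;T-(z+z')\,\omega(e,\Delta)\big)
\]
has norm $O(\rho)$. The first coordinate gives $|z'-z|\le C\rho$, so $|z+z'|\ge R/C$. The second then gives $|\omega(e,\Delta)|\le C\rho^2/R$. As $e$ is arbitrary, \eqref{fibre} follows.

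Write $\pi f(v,0)=(P_1(v),P_2(v))$. Let $\approx$ denote equality up to $C\rho^{1-c/2}$, where $\rho$ is now one plus the sum of the norms of the variables. Put $\phi_1(z)=P_1(z,0)$ and $\phi_2(z)=P_2(0,z)$. By \eqref{fibre} and Lemma \ref{lines} in the two coordinate directions, $P_i(v_1,v_2)\approx\phi_i(v_i)$. In the diagonal direction they give
\[
\phi_1(y+z)-\phi_1(y)\approx\phi_2(z).
\]
Taking $y=0$ and $y=z$, we get $\phi_1\approx\phi_2$ and $\phi_1(2z)\approx2\phi_1(z)$. As in Hyers' argument \cite{Hy}, summing a geometric series gives $2^{-m}\phi_1(2^mz)\approx\phi_1(z)$, uniformly in $m$. For $z\neq0$, choose $m$ with $r_j/4\le2^m|z|<r_j$ and let $j\to\infty$. This shows that $\phi_1(z)\approx z$.

Thus $|\pi f(x)-\pi x|\le C(1+\|x\|)^{1-c/2}$. Lemma \ref{area}, applied along a geodesic from $o$ to $x$, gives $d(f(x),x)\le C(1+\|x\|)^{1-c/4}$.
\end{proof}

\section{Proof of Theorem \ref{complex}}\label{pc}

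Normalize the volume so that $\Gamma$ has covolume one, and let $V$ be the volume of the unit ball. Put $\kappa_X=-\log(1-p)$ and $\kappa_Y=-\log(1-p')$. By the Borel--Cantelli lemma, almost surely there is $K$ such that
\begin{equation}\label{holes}
d(x,X)+d(x,Y)\le K\big(\log(2+\|x\|)\big)^{1/8},\qquad x\in G.
\end{equation}

Suppose that \eqref{holes} holds and that $h\colon X\to Y$ is a $K$-quasi-isometry. Extend $h$ to $G$ by first passing to a nearest point of $X$. Then $h(o)^{-1}h$ is a $K'$-map, with $K'=K'(K)$. Theorem \ref{rigid} provides a graded automorphism $\Phi$, characterized by $d(h(x),\Phi(x))=o(\|x\|)$. A quasi-inverse of $h$ has the automorphism $\Phi^{-1}$.

Let $J(\Phi)$ be the factor by which $\Phi$ multiplies volumes. Exchanging $X$ and $Y$ inverts the ratio $J(\Phi)\kappa_Y/\kappa_X$. It is therefore enough to prove, for each $K$, that the following event $\mathcal A$ is null: \eqref{holes} holds, and there is a $K$-quasi-isometry $h\colon X\to Y$ with
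\[
\|h(o)\|\le K,\qquad J(\Phi)\kappa_Y\ge\kappa_X.
\]
Let $c=c(K')$ be the exponent in Theorem \ref{rigid}. Fix an integer $m\ge2/c$, and $\eps>0$ with $(8-c)(1-\eps)^8>8-2c$. Constants may depend on all these choices. We let $R\to\infty$ and define $s$ by
\[
\kappa_XVs^8=(8-c)\log R.
\]

\smallskip
\noindent\textbf{Cavities in $X$.} Let $\mathcal N$ be a maximal $\sqrt s$-separated subset of $\Gamma\cap B(o,s)$ that contains $o$. Then $|\mathcal N|=O(s^4)$. Call $x\in\Gamma$ a \emph{cavity} if $X\cap B(x,s)=x\mathcal N$ and every point of $B(x,s^2)$ is within $3\sqrt s$ of $X$. The first condition has probability $R^{-8+c+o(1)}$. Given the first, the second is automatic on $B(x,s+\sqrt s)$, and elsewhere it holds with probability $1-o(1)$ by a union bound.

Being a cavity depends only on $X\cap B(x,2s^2)$, so a ball of radius $R$ offers $R^{8-o(1)}$ independent trials. Hence, with probability tending to one, there are cavities $x_1,\dots,x_m$ with norms $O(R)$ and mutual distances at least $R$. We choose them as functions of $X$.

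\smallskip
\noindent\textbf{Their images.} Assume $\mathcal A$. For all $y\in G$,
\[
d(x_iy,X)\le C\big(\sqrt s+\|y\|^{1/2}\big).
\]
For $\|y\|<s^2$ this is part of the definition of a cavity. Otherwise it follows from \eqref{holes}, because $(\log R)^{1/8}=O(s)$. So
\[
y\mapsto\delta_{1/\sqrt s}\big(h(x_i)^{-1}h(x_i\,\delta_{\sqrt s}\,y)\big)
\]
is a $K''$-map, with $K''$ independent of $R$. Its behaviour at infinity shows that its automorphism is again $\Phi$. Put $y_i=h(x_i)\in\Gamma$. Theorem \ref{rigid} gives
\begin{equation}\label{local}
d\big(h(x_iy),\,y_i\Phi(y)\big)=o(s)\qquad\text{uniformly for }\|y\|=O(s).
\end{equation}

The linear parts of the $K'$-bi-Lipschitz graded automorphisms form a bounded subset of two spaces of real dimension $8$. Fix a $1/R$-dense subset with $O(R^8)$ elements, and let $\Psi$ be an automorphism from it that approximates $\Phi$. By \eqref{close}, $d(\Phi(y),\Psi(y))\le CR^{-1/2}\|y\|$. So \eqref{local} also holds with $\Psi$, and
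\begin{equation}\label{where}
d(y_i,\Psi(x_i))\le CR^{1-c},\qquad J(\Psi)\kappa_Y\ge(1-C/R)\,\kappa_X.
\end{equation}

We claim that $S_i=y_i\Psi(B(o,(1-\eps)s))$ contains $O(s^4)$ points of $Y$. Such a point is within distance $K$ of $h(x_iy)$ for some $x_iy\in X$, and $\|y\|=O(s)$ because $h$ is a quasi-isometry. By \eqref{local}, $\|y\|<s$ for large $R$, so $y\in\mathcal N$. This proves the claim.

\smallskip
\noindent\textbf{Counting.} Condition on $X$, and fix $\Psi$ and $y_1,\dots,y_m$ satisfying \eqref{where}. For large $R$ the sets $S_i$ are disjoint, and each has $(1+o(1))J(\Psi)V(1-\eps)^8s^8$ lattice points. The probability that $S_i$ contains only $O(s^4)$ points of $Y$ is therefore at most
\[
\exp\big(-(1-o(1))\,\kappa_XV(1-\eps)^8s^8\big)\le R^{-8+2c},
\]
and these $m$ events are independent. There are $O(R^8)$ choices of $\Psi$, and then $O(R^{8-8c})$ choices of each $y_i$. Hence
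\[
\PP(\mathcal A)\le o(1)+CR^{8-6cm},
\]
which tends to zero. \qed

\section{Grouping}\label{group}

From now on $G=\HH_n(\RR)$. We group the holes of $X$ and of $Y$ into bad cells of increasing levels, and give each bad cell a mass. Two devices come from Basu and Sly \cite{BS} (see also \cite{BSS}). A defect is measured by the probability that the other set can accommodate it, and a good region must accommodate all mild defects. The rule that a group inherits the masses of its parts, less a discount depending on the level, is adapted from the grouping procedure of Kesten, Sidoravicius and Vares, presented in \cite[Section 3]{KLSV}.

\medskip
\noindent\textbf{Cubes.} We use a periodic form of the nested cubes of \cite{Ch}. Fix a large integer $b$ and let $\Gamma_j=\delta_{b^j}(\ZZ^{2n}\times\ZZ)$. Send each point of $G$ to a nearest point of $\Gamma_0$, and each point of $\Gamma_j$ to a nearest point of $\Gamma_{j+1}$. Break ties measurably and equivariantly under the target lattice. The points of $G$ that are eventually sent to $z\in\Gamma_j$ form the \emph{cube} with centre $z$ and \emph{size} $b^{j+1}$.

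The cubes of a given size partition $G$ and are translates of one another. The partitions are nested, and $\Gamma_j$ permutes the cubes of each size up to $b^{j+1}$. Summing the displacements shows that, for large $b$, a cube of size $r$ has diameter at most $r$ and contains the ball of radius $\sigma r$ about its centre, where $\sigma\in(0,1)$ is a constant. Let $N_0$ bound the number of cubes of size $r$ that meet a ball of radius $3r$.

\medskip
\noindent\textbf{Parameters.} Put
\[
\alpha=100Q,\quad\xi=\alpha(Q+3),\quad\theta=\frac1{50N_0},\quad\Lambda=\frac\xi\theta,\quad q_0=\xi(N_0+1),\quad N=N_0q_0.
\]
There are constants $\kappa_\pm>0$ such that a cube of large size $r$ misses $X$ with probability between $e^{-\kappa_+r^Q}$ and $e^{-\kappa_-r^Q}$, and likewise for $Y$. Fix $\lambda\ge4$ with
\begin{equation}\label{lambda}
\Lambda\kappa_+(2/\lambda)^Q\le\kappa_-/2.
\end{equation}
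Finally, let $L_0$ be a power of $b$, large in terms of everything chosen so far, and put $L_k=L_{k-1}^\alpha$. Constants $C$ do not depend on $L_0$ or $k$. A \emph{$k$-cell} is a cube of size $L_k$. We identify a set of cells with its union.

An affine map, or its linear part $A$, is \emph{admissible} if
\[
|v|/(2\lambda)\le|Av|\le2|v|/\lambda\qquad\text{for all }v.
\]
Fix an $L_k^{-3}$-dense set $\mathcal A_k$ of admissible linear parts, with $|\mathcal A_k|\le L_k^C$.

\medskip
\noindent\textbf{The construction.} A \emph{configuration} labels each $0$-cell good or bad. In the configuration of $X$, a $0$-cell is bad if it misses $X$, and likewise for $Y$. One of the two sides $X,Y$ will be called the \emph{owner} and the other the \emph{host}. The definitions below are deterministic. They are made simultaneously for all configurations and for both choices of the owner.

By induction on $k$ we declare each $k$-cell good or bad, and give each bad cell $P$ a mass $m(P)>0$. The mass $m(S)$ of a set of bad $k$-cells is the sum of their masses. Such a set is \emph{isolated} if it is finite and no other bad $k$-cell is within distance $10L_k$ of it.

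Let $S$ be an isolated set of the owner and $a$ an admissible map. The \emph{zone} $Z_k(S,a)$ is the set of $k$-cells within distance $L_k$ of $a(S)$. It has at most $N_0|S|$ cells. We also define a set $E_k(S,a)$ of configurations of the host, which expresses that the host accommodates $S$ at the position $a(S)$. For $S=\emptyset$ it imposes no condition.

\medskip
\noindent\textbf{Level 0.} Each bad $0$-cell has mass $N_0+\kappa_+(2L_0/\lambda)^Q$. The event $E_0(S,a)$ requires that a cell of the zone be bad if and only if its closed $1$-neighbourhood is contained in $a(S)$.

\medskip
\noindent\textbf{Level $k\ge1$.} Whenever the level $k$ is understood, we write
\[
L=L_k,\qquad\ell=\theta\log L,\qquad g=L^{1/(100(N+1))},\qquad\rho_j=g^{3j}\rho_0,
\]
where $\rho_0=L^{0.7}$ on the side $X$ and $\rho_0=L^{0.1}$ on the side $Y$. Note that $\rho_{N+1}=L^{0.03}\rho_0$, $L_{k-1}^Q=L^{0.01}$ and $e^{N_0\ell}=L^{0.02}$.

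\smallskip
\noindent\emph{(a) Islands.} Consider the nonempty sets $I$ of at most $N$ bad $(k-1)$-cells which, for some $j\le N$, have diameter at most $3\rho_j$ and are at distance at least $\rho_{j+1}/2$ from all other bad $(k-1)$-cells. Two such sets are nested or disjoint. The maximal ones are called \emph{islands}. The \emph{radius} $\rho(I)$ of an island is $\rho_j$ for the least such $j$.

A bad $(k-1)$-cell that belongs to no island is \emph{crowded}. Within distance $\rho_{N+1}$ of its centre there are more than $N$ centres of bad $(k-1)$-cells. Otherwise two consecutive balls of radii $\rho_j,\rho_{j+1}$ would contain the same centres, and the cell would lie in an island. Some $k$-cell thus contains more than $q_0$ of these nearby cells.

\smallskip
\noindent\emph{(b) Rich cubes.} A \emph{test cube} is a cube of size $r\in[L^{0.1},L]$. Let $z$ be its centre. A \emph{request} to the cube consists of:
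\begin{itemize}
\item a configuration of the owner, and an isolated set $I$ of at most $N$ of its bad $(k-1)$-cells, with diameter at most $\sigma r/10$ and mass at most $N_0\ell$;
\item the centre $x$ of a cell of $I$, and an element $A\in\mathcal A_k$.
\end{itemize}
The cube is \emph{rich} for the host if, for every request, there is an integer $\tau\in[0,L^{0.1}]$ such that $E_{k-1}(I,a)$ occurs with
\begin{equation}\label{place}
a(y)=z\,(0,\tau)\,\Phi_A(x^{-1}y).
\end{equation}
The zones of all these events lie inside the cube.

\smallskip
\noindent\emph{(c) Masses.} For a $k$-cell $P$, let $q(P)$ be the number of bad $(k-1)$-cells in $P$, and $M(P)$ their total mass. The cell is \emph{good} if $q(P)\le q_0$, $M(P)\le\ell$, and all test cubes in $P$ are rich. Otherwise it is \emph{bad}, with mass
\begin{equation}\label{mass}
m(P)=(M(P)-\ell)_++q(P)+N_0+N_0\,\ell\,\mathbf 1\{q(P)>q_0\}.
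\end{equation}

\smallskip
\noindent\emph{(d) Events.} Let $S$ be an isolated set of bad $k$-cells of the owner. The \emph{heavy islands} of $S$ are the islands that have a cell inside $S$. Let $S^{\rm cr}$ be the set of crowded cells within distance $L$ of $S$, and let $H(S)$ be the union of $S^{\rm cr}$ and the heavy islands. By (a) and isolation, each cell of $S^{\rm cr}$ is within $L^{0.8}$ of some $P\in S$ with $q(P)>q_0$. So $H(S)$ lies within $L^{0.9}$ of $S$, and $S^{\rm cr}$ is isolated at level $k-1$, as is every island.

For admissible $a$, let $W(S,a)$ be the set of $(k-1)$-cells within $L^{0.06}$ of $a(H(S))$. The event $E_k(S,a)$ requires integers $\tau_I\in[0,L^{0.1}]$, one for each heavy island $I$, such that with $a_I(y)=a(y(0,\tau_I))$:
\begin{itemize}
\item[(E1)] $E_{k-1}(S^{\rm cr},a)$ and all the events $E_{k-1}(I,a_I)$ occur;
\item[(E2)] every bad $(k-1)$-cell of the host inside $Z_k(S,a)$ belongs to the zone of one of the events in (E1);
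\item[(E3)] every test cube inside $Z_k(S,a)$ and disjoint from $W(S,a)$ is rich.
\end{itemize}
The zones in (E1) lie in $W(S,a)$, which lies within $L/3$ of $a(S)$. They are pairwise disjoint for every choice of the $\tau_I$, because the images under $a$ of the heavy islands and of $S^{\rm cr}$ are at least $L^{0.1}$ apart.

\begin{remark}\label{locality}\rm
The following facts are immediate by induction. The label and the mass of a $k$-cell depend only on the configuration inside it. The event $E_k(S,a)$ involves the host only inside $Z_k(S,a)$. It is determined by $S$, $a$ and the configuration of the owner within $2L_k$ of $S$. All definitions at level $k$ are equivariant when either side is translated by the centre of a $k$-cell.
\end{remark}

We need two estimates, which are proved in the Appendix.

\begin{lemma}\label{prob}
For every $k\ge0$ and on either side, the following hold.
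\begin{itemize}
\item[(i)] Every $k$-cell $P$ satisfies $\EE\big[e^{\Lambda m(P)};\,P\text{ is bad}\big]\le L_k^{-\xi}$.
\item[(ii)] For every configuration of the owner, every isolated set $S$ of bad $k$-cells and every admissible $a$, the random host satisfies $\PP(E_k(S,a))\ge e^{-m(S)}$.
\end{itemize}
\end{lemma}

\section{Proof of Theorem \ref{real}}\label{pr}

We build the homeomorphism from the large scales down. Fix two configurations, that of $X$ in the source and that of $Y$ in the target. For a contact map $\varphi$, the map from owner to host is $\varphi_X=\varphi$ or $\varphi_Y=\varphi^{-1}$.

A \emph{patch} of level $k$ consists of an owner $O\in\{X,Y\}$, a nonempty isolated set $S$ of its bad $k$-cells, called the \emph{core}, and an admissible map $a$ for which $E_k(S,a)$ occurs. Its \emph{traces} are $S$ on the side of the owner and $\varphi_O(S)$ on the other side. Put $\eta_k=\sum_{j>k}(\log L_j)^{-1/2}$, so that $\eta_0\le1/10$.

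\begin{definition}
A $k$-matching is a contact map $\varphi$ and a family of patches of level $k$ such that:
\begin{itemize}
\item[(M1)] $D\varphi$ and $D(\varphi^{-1})$ are $L_k^{-10}$-Lipschitz, and at each point there is $\nu\in[1/\lambda,\lambda]$ with $e^{-\eta_k}\nu|v|\le|D\varphi\,v|\le e^{\eta_k}\nu|v|$ for all $v$;
\item[(M2)] for each patch, $d(\varphi_O,a)\le1$ on the $L_k^2$-neighbourhood of the core;
\item[(M3)] on both sides, the traces of distinct patches are at least $L_k^2$ apart;
\item[(M4)] every bad $k$-cell of either side belongs to the core of a patch owned by that side, or to the zone of a patch hosted by it.
\end{itemize}
\end{definition}

Condition (M1) is symmetric under inversion, and makes $\varphi$ $2\lambda$-bi-Lipschitz.

\begin{proposition}\label{descent}
If $k\ge1$ and $\varphi$ is the map of a $k$-matching, then there is a $(k-1)$-matching with map $w_Y^{-1}\circ\varphi\circ w_X$. Here $w_O$ moves every point by at most $L_k^{0.8}$, and fixes the points farther than $L_k^{0.8}$ from all bad $(k-1)$-cells of the side $O$.
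\end{proposition}

\begin{proof}
\emph{The new cores.} Call a bad $(k-1)$-cell \emph{covered} if it lies in the zone of a patch hosted by its side, and \emph{free} otherwise. Let $(S,a)$ be a patch. By (E2), the covered cells in its zone lie in $W(S,a)$, hence within $L/3$ of $a(S)$. On the other hand,
\begin{equation}\label{free}
\text{every free cell of the host is farther than $L$ from }a(S).
\end{equation}
So free and covered cells of one side are more than $L/2$ apart, and each island is entirely free or entirely covered.

By (M4), a free cell lies in a good $k$-cell or in a core. Call a free island \emph{light} if it lies in good $k$-cells; its mass is then at most $N_0\ell$. Every other free island is a heavy island of a core. A free crowded cell is close to more than $q_0$ free cells of a single $k$-cell. That $k$-cell is bad, so it belongs to a core $S$, and the crowded cell belongs to $S^{\rm cr}$. Conversely, the cells of $H(S)$ are free by (M3).

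The free cells are thus partitioned into light islands, heavy islands and sets $S^{\rm cr}$. These will be the new cores. For the last two kinds, (E1) supplies the affine maps.

For each free island $I$, choose the centre $x_I$ of one of its cells and put $B_I=B(x_I,g^2\rho(I))$. On each side these balls are at least $L^{0.1}$ from one another and from the crowded cells. Their radii are at most $L^{0.73}$ on the side $X$, and at most $L^{0.13}$ on the side $Y$. The maps $w_X,w_Y$ will be the identity off these balls. On $B_I$ they will be given by Lemma \ref{surgery} with $x=x_I$ and $\rho=\rho(I)$, so we only have to choose $y$ and $\mu$.

\smallskip
\noindent\emph{Construction of $w_X$.} For a heavy island take $y=x_I(0,\tau_I)$ and $\mu=1$. Then $w_X(z)=z(0,\tau_I)$ on $B(x_I,10\rho)$. By (M2), $d(\varphi w_X,a_I)\le1$ on this ball.

Let $I$ be light, and put $B=B(\varphi(x_I),g\rho/(2\lambda))$. By \eqref{free} and (M2), the point $\varphi(x_I)$ is at least $(L-1)/(2\lambda)$ from every core owned by $Y$. So $B$ meets no such core. For a patch $(S,a)$ owned by $X$, the island $I$ is at least $g^3\rho/2$ from $H(S)$. So $\varphi(x_I)$ is at least $g^3\rho/(4\lambda)-1$ from $a(H(S))$, and $B$ misses $W(S,a)$.

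It follows from (M4), (E2) and (E3) that every test cube inside $B$ is rich. It also follows that the bad $(k-1)$-cells of $Y$ that meet $B$ lie in good $k$-cells, so there are at most $N$ of them. Since $B$ contains $N+1$ well separated balls of radius $\sqrt g\rho$, one of these meets no bad $(k-1)$-cell. Let $P$ be a cube that contains the centre of this ball and has size between $30\rho/\sigma$ and $30b\rho/\sigma$. It is a rich test cube.

Let $\nu$ be the number given by (M1) at $x_I$, and put $\mu=1/(\lambda\nu)\in[\lambda^{-2},1]$. Then $\mu D\varphi(x_I)$ is admissible. Choose $A\in\mathcal A_k$ within $L^{-3}$ of it. Richness of $P$ gives a map $a_I$ of the form \eqref{place}, with $x=x_I$, for which $E_{k-1}(I,a_I)$ occurs. Take $y=\varphi^{-1}(a_I(x_I))$, which is within $g\rho$ of $x_I$. By (M1),
\begin{equation}\label{osc}
\text{the oscillation of $D\varphi$ on $B_I$ is at most }\rho^{-3}.
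\end{equation}
The maps $\varphi w_X$ and $a_I$ agree at $x_I$, and their derivatives differ by at most $2\rho^{-3}$ on $B(x_I,10\rho)$. By \eqref{close}, $d(\varphi w_X,a_I)\le1$ on this ball. By the choice of $P$,
\begin{equation}\label{clear}
\varphi w_X(B(x_I,10\rho))\text{ is at least $\rho$ from all bad $(k-1)$-cells of }Y.
\end{equation}

Put $\psi=\varphi w_X$. On $B_I$, by Lemma \ref{surgery}(ii) and \eqref{osc}, the bounds in (M1) hold for $D\psi$ with a number in $[\mu\nu,\nu]\subset[1/\lambda,\lambda]$, and with $\eta_k$ increased by at most $C/\log L$. This includes the heavy islands, for which $\mu=1$. By Lemma \ref{surgery}(iii), $D\psi$ and $D(\psi^{-1})$ are $CL^{-0.7}$-Lipschitz.

\smallskip
\noindent\emph{Construction of $w_Y$.} Repeat the construction with the sides exchanged and with $\psi^{-1}$ in place of $\varphi$. The properties that were used remain valid:
\begin{itemize}
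\item For a patch $(S,a)$ owned by $Y$, \eqref{free} shows that $w_X$ is the identity within $L/2$ of $a(S)$. So $d(\psi^{-1},a)\le1$ within $L/4$ of $S$.
\item The map $\psi^{-1}$ is within $L^{0.8}$ of $\varphi^{-1}$. So it sends the free cells of $Y$ at least $L/(3\lambda)$ from the cores owned by $X$.
\item On the balls $B_I$ of the side $Y$, the oscillation of $D(\psi^{-1})$ is at most $CL^{0.13-0.7}\le\rho(I)^{-3}$. This is \eqref{osc}.
\end{itemize}
We obtain $w_Y$, and put $\varphi'=(\psi^{-1}w_Y)^{-1}=w_Y^{-1}\varphi w_X$.

\smallskip
\noindent\emph{Verification.} The derivatives of $\varphi'$ and of its inverse are $CL^{-0.1}$-Lipschitz, and $CL^{-0.1}\le L_{k-1}^{-10}$. The exponent $\eta_k$ has increased by at most $C/\log L\le(\log L)^{-1/2}$. This gives (M1).

Condition (M2) holds by construction for the new patches owned by $Y$. For those owned by $X$ it holds with $\psi$, and $w_Y$ is the identity on the images of the relevant neighbourhoods. This follows from \eqref{free} for the heavy islands and the sets $S^{\rm cr}$. For the light islands it follows from \eqref{clear}, as $\rho\ge L^{0.7}$ there.

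New cores on the same side are at least $L^{0.1}$ apart. By \eqref{free} and \eqref{clear}, the image of a new core of $X$ is at least $L^{0.1}$ from all free cells of $Y$. Since $\varphi'$ is $2\lambda$-bi-Lipschitz and $L^{0.1}/(2\lambda)\ge L_{k-1}^2$, we get (M3). Finally, the free cells lie in new cores, and by (E2) the covered cells lie in new zones. This is (M4).
\end{proof}

Let $\widehat X$ and $\widehat Y$ be the unions of the good $0$-cells on the two sides.

\begin{lemma}\label{bottom}
If $\varphi$ is the map of a $0$-matching, then $\varphi(\widehat X)$ and $\widehat Y$ are at Hausdorff distance at most $6\lambda^2L_0$.
\end{lemma}

\begin{proof}
By symmetry it suffices to show that $d(\varphi(x),\widehat Y)\le3\lambda L_0$ for $x\in\widehat X$. We may assume that the $0$-cell $P$ containing $\varphi(x)$ is bad.

Suppose that $P$ is in the zone of a patch $(S,a)$ owned by $X$. By $E_0(S,a)$, the $1$-neighbourhood of $P$ lies in $a(S)$. By (M2), $\varphi(x)$ is within $1$ of $\varphi(S)$, so $x$ is within $2\lambda$ of $S$ and $d(a(x),\varphi(x))\le1$. Hence $a(x)\in a(S)$, contradicting $x\in\widehat X$.

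So $P$ is in the core of a patch $(S,a)$ owned by $Y$, and $d(x,a(\varphi(x)))\le1$. The cell of $x$ is good and belongs to the zone. Its $1$-neighbourhood therefore contains a point $a(y)$ with $y\notin S$, and $d(y,\varphi(x))\le2\lambda(L_0+2)\le3\lambda L_0$. By (M3) and (M4), the cell of $y$ is good.
\end{proof}

\noindent\emph{Conclusion of the proof of Theorem \ref{real}.} By Lemma \ref{prob}(i), the probability that a bad $(j-1)$-cell of $X$ or $Y$ meets $B(o,L_j)$ is at most $CL_j^{-3}$. So almost surely this happens for no $j>k_0$, where $k_0$ is random.

Fix $k>k_0$. The $k$-cell centred at $o$ is good on both sides. Repeat its two configurations periodically over all $k$-cells. By Remark \ref{locality}, every $k$-cell is now good, so the identity with no patches is a $k$-matching. Applying Proposition \ref{descent} $k$ times, we obtain a $0$-matching of the periodic configurations, with map $\varphi_k$.

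At each step $j>k_0$ there is no bad $(j-1)$-cell within $\sigma L_j/2$ of $o$, so both $w_X$ and $w_Y$ fix $o$. Therefore
\[
\|\varphi_k(o)\|\le(2\lambda+1)\sum_{j\le k_0}L_j
\]
for all $k$. By the Arzel\`a--Ascoli theorem, along a subsequence the maps $\varphi_k$ and their inverses converge locally uniformly. The limit $\varphi$ is a $2\lambda$-bi-Lipschitz homeomorphism. The periodic configurations agree with the true ones on $B(o,\sigma L_k)$, so Lemma \ref{bottom} passes to the limit. Since $X$ and $Y$ are within Hausdorff distance $L_0$ of $\widehat X$ and $\widehat Y$, the theorem holds with $K=7\lambda^2L_0$. \qed

\section{Appendix. Proof of Lemma \ref{prob}}

We prove both parts together, by induction on $k$.

\medskip
\noindent\textbf{Level 0.} By \eqref{lambda}, the expectation in (i) is at most $\exp(\Lambda N_0-\kappa_-L_0^Q/2)\le L_0^{-\xi}$. The event $E_0(S,a)$ prescribes the labels of at most $N_0|S|$ cells. Those required to be bad lie in $a(S)$, so by comparing volumes there are at most $(2/\lambda)^Q|S|$ of them. Each is bad with probability at least $e^{-\kappa_+L_0^Q}$, and each of the others is good with probability at least $e^{-1}$. This gives (ii).

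\medskip
Now let $k\ge1$ and assume the lemma at level $k-1$. Note that $L_{k-1}^{-\xi}=L^{-Q-3}$.

\medskip
\noindent\textbf{Independent trials.} Let $I$ be a set of at most $N$ $(k-1)$-cells and let $a$ be admissible. Consider the maps $y\mapsto a(y)(0,\chi\tau)$, for integers $\tau\in[0,L^{0.1}]$ and a fixed number $\chi$ with $|\chi|\ge(2\lambda)^{-2}$. The maps in \eqref{place} and in (E1) both have this form.

If the zones of $I$ for $\tau$ and $\tau'$ meet, then there are centres $y,y'$ of cells of $I$ such that $a(y)(0,\chi\tau)$ and $a(y')(0,\chi\tau')$ are within $5L_{k-1}$. By \eqref{gauge}, each pair $y,y'$ confines $\tau-\tau'$ to an interval of length $CL_{k-1}^2$. We can therefore choose greedily $T=\lceil L^{0.05}\rceil$ values of $\tau$ with pairwise disjoint zones. The corresponding events $E_{k-1}$ are independent.

\medskip
\noindent\textbf{Rich cubes.} For a given request, each trial succeeds with probability at least $e^{-N_0\ell}=L^{-0.02}$. So all trials fail with probability at most $\exp(-L^{0.03})$.

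To count the requests, we may assume by Remark \ref{locality} that $x=o$. There are then at most $L^C$ choices of $I$ and $A$. The configuration of the owner matters only within $2L_{k-1}$ of $I$, where it has at most $2^{NN_0L^{0.01}}$ possibilities. Hence
\begin{equation}\label{rich}
\PP(\text{a given test cube is not rich})\le\exp(-L^{0.02}).
\end{equation}

\medskip
\noindent\textbf{Proof of (i).} A $k$-cell $P$ contains at most $L^Q$ test cubes and at most $L^Q$ $(k-1)$-cells. The labels and masses of the latter are independent, so for $j\ge1$
\[
\EE\big[e^{\Lambda(M(P)+q(P))};\,q(P)=j\big]\le\big(e^\Lambda L^QL^{-Q-3}\big)^j\le L^{-2j}.
\]
A bad cell falls into one of three cases: $q(P)>q_0$; or $q(P)\le q_0$ and $M(P)>\ell$; or neither holds and some test cube in $P$ is not rich. Since $e^{\Lambda\ell}=L^\xi$, we see from \eqref{mass} and \eqref{rich} that these cases contribute at most
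\[
2e^{\Lambda N_0}L^{\xi N_0-2(q_0+1)},\qquad2e^{\Lambda N_0}L^{-\xi-2},\qquad e^{\Lambda(q_0+N_0)}L^Q\exp(-L^{0.02}).
\]
The sum is at most $L^{-\xi}$.

\medskip
\noindent\textbf{Proof of (ii).} For each heavy island $I$ of $S$, choose $T$ trials with disjoint zones. Let $F_I$ be the event that some trial succeeds and that the zones of the other trials contain only good $(k-1)$-cells. A given zone contains a bad cell with probability at most $\eps=NN_0L^{-Q-3}$.

If some trial has probability at least $1/2$, then $\PP(F_I)\ge\frac12(1-\eps)^T$. Otherwise, note that some trial succeeds with probability at least $\frac12\min\{1,Te^{-m(I)}\}$. Given the index of the first success, the other zones are independent, and each contains only good cells with probability at least $1-2\eps$. As $T\ge e^{N_0\ell}$, in both cases
\[
\PP(F_I)\ge\exp\big(-1-(m(I)-N_0\ell)_+\big).
\]

Let $U\subset W(S,a)$ be the union of all trial zones and of $Z_{k-1}(S^{\rm cr},a)$. In each $k$-cell of $Z_k(S,a)$, require that all $(k-1)$-cells outside $U$ be good and that all test cubes disjoint from $W(S,a)$ be rich. By a union bound, each of these requirements has probability at least $e^{-1}$.

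These requirements, the events $F_I$ and the event $E_{k-1}(S^{\rm cr},a)$ involve disjoint sets of $0$-cells, and together they imply $E_k(S,a)$. Thus
\begin{equation}\label{cost}
-\log\PP(E_k(S,a))\le N_0|S|+\sum_I1+\sum_I(m(I)-N_0\ell)_++m(S^{\rm cr}).
\end{equation}

Each heavy island has a cell inside $S$, so $\sum_I1\le\sum_{P\in S}q(P)$. An island meets at most $N_0$ $k$-cells. Summing over all $k$-cells $P$, we therefore have
\[
(m(I)-N_0\ell)_+\le\sum_P\big(m(I\cap P)-\ell\big)_+.
\]
Each $k$-cell that meets $S^{\rm cr}$ is within $L$ of some $P\in S$ with $q(P)>q_0$. So
\[
m(S^{\rm cr})\le\sum_P\big(m(S^{\rm cr}\cap P)-\ell\big)_++N_0\,\ell\,\big|\{P\in S\colon q(P)>q_0\}\big|.
\]
The function $x\mapsto(x-\ell)_+$ is superadditive on $[0,\infty)$, so the positive parts that involve a given $P$ add up to at most $(M(P)-\ell)_+$. If $P$ meets $H(S)$ and is not in $S$, then it is good by isolation, and this quantity vanishes. By \eqref{mass}, the right side of \eqref{cost} is therefore at most $m(S)$. \qed

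\end{document}
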